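# A uniform spectral gap for kinetic Brownian motion at small noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold with Anosov geodesic flow, kinetic Brownian motion converges to equilibrium at an exponential rate that does not degenerate as the noise $\varepsilon$ tends to $0$. Its dissipation time has exact order $\log(1/\varepsilon)$. This answers a question of Tao and Zworski. We also prove Drouot's conjecture on the limit of the optimal rate for all negatively curved locally symmetric spaces, and for a class of manifolds of variable curvature.

## 1. Introduction

### 1.1 The problem and previous results

Let $M$ be a closed connected manifold of negative curvature. Let $X$ be the geodesic vector field on $SM$ and $\Delta_V\ge0$ the Laplacian of the fibres. Kinetic Brownian motion is governed by
$$P_\varepsilon=X+\varepsilon\Delta_V,\qquad U_\varepsilon(t)=e^{-tP_\varepsilon}.$$
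Let $\Pi$ be the orthogonal projection onto constants. The optimal rate of convergence to equilibrium is
$$\nu_\varepsilon=-\lim_{t\to\infty}t^{-1}\log\|U_\varepsilon(t)-\Pi\|_{L^2\to L^2}.$$

The resolvent $(X-\lambda)^{-1}:C^\infty\to\mathcal D'$ continues meromorphically from $\operatorname{Re}\lambda<0$ [FS]. Its poles are the Pollicott–Ruelle *resonances*. Let $\beta_0$ be the infimum of the real parts of the nonzero resonances.

The best previous results are as follows.

- Baudoin and Tardif [BT] proved $\nu_\varepsilon>0$ for fixed $\varepsilon$. The limit $\varepsilon\to\infty$ was settled in [KWW, RT1, RT2].
- Drouot [D] proved that the eigenvalues of $P_\varepsilon$ converge to the resonances as $\varepsilon\to0$, *on compact subsets of $\mathbb C$* (see also [S]). This gives $\limsup\nu_\varepsilon\le\beta_0$. It gives no lower bound, since eigenvalues with large imaginary part are not controlled. He conjectured that $\nu_\varepsilon\to\beta_0$ [D, §1].
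- For *elliptic* noise, Dyatlov and Zworski [DZ] proved a uniform gap. Tao and Zworski [TZ] deduced the bound $C\varepsilon^{-K}e^{-\beta t}$ for some $K$, and asked whether it holds for kinetic Brownian motion [TZ, end of §1].

The difficulty is that the symbol of $\Delta_V$ vanishes on the trapped set in $T^*(SM)$. I know of no earlier positive lower bound for $\nu_\varepsilon$ that is uniform as $\varepsilon\to0$, even on a hyperbolic surface.

### 1.2 Results

We work more generally. Let $N$ be a closed connected manifold of dimension $D=2d+1$ with a contact form $\alpha$, and use the contact volume. Assume that the Reeb field $X$ generates an Anosov flow $\varphi_t$, so that $\ker\alpha=E_u\oplus E_s$. Let $V_j$ be finitely many smooth divergence-free vector fields such that
$$\operatorname{span}\{V_j(x),[X,V_j](x)\}_j=\ker\alpha_x\quad\text{for all }x\in N.\tag{H}$$
Put $P_\varepsilon=X-\varepsilon\sum V_j^2$.

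Kinetic Brownian motion has this form whenever the geodesic flow is Anosov. Take the infinitesimal rotations of the fibres in local orthonormal frames, multiplied by cutoffs $\chi_i$ on $M$ with $\sum\chi_i^2=1$.

Let $\Lambda_-\le\Lambda_+$ be the smallest and largest asymptotic expansion rates of $d\varphi_t$ on $E_u$, and let
$$\gamma=\lim_{t\to\infty}t^{-1}\log\min_x|\det d\varphi_t|_{E_u(x)}|\ \ge\ d\Lambda_- .$$

**Theorem 1.** *Let $0<\beta<\gamma/2$ and $K>\beta/\Lambda_-$, and assume that no resonance has real part $\beta$. For small $\varepsilon>0$, the spectrum of $P_\varepsilon$ in the whole half-plane $\{\operatorname{Re}\lambda\le\beta\}$ is finite. As $\varepsilon\to0$ it converges, with multiplicities, to the resonances in that half-plane. If $Q_\varepsilon$ is the corresponding spectral projector, then, with $C$ independent of $\varepsilon$,*
$$\|U_\varepsilon(t)(1-Q_\varepsilon)\|_{H^K\to H^{-K}}\le Ce^{-\beta t}\qquad(t\ge0),$$
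$$\|U_\varepsilon(t)(1-Q_\varepsilon)\|_{L^2\to L^2}\le C\varepsilon^{-K}e^{-\beta t}\qquad(t\ge2).$$

The next theorem answers the question of Tao and Zworski. It has the same range of $\beta$ as their elliptic result, and an explicit $K$.

**Theorem 2.** *Let $0<\beta<\min(\beta_0,\gamma/2)$ and $K>\beta/\Lambda_-$. For small $\varepsilon>0$ and all $t\ge0$,*
$$\|U_\varepsilon(t)-\Pi\|_{L^2\to L^2}\le C\varepsilon^{-K}e^{-\beta t}.\tag{1}$$
*For $t\ge2$, the $L^1\to L^\infty$ norm is at most $C\varepsilon^{-K-d-1}e^{-\beta t}$. For each $c\in(0,1)$, the first time $T_\varepsilon$ at which the left side of (1) is at most $c$ satisfies*
$$\frac1{\Lambda_+}\le\liminf_{\varepsilon\to0}\frac{T_\varepsilon}{\log(1/\varepsilon)}\le\limsup_{\varepsilon\to0}\frac{T_\varepsilon}{\log(1/\varepsilon)}\le\frac1{\Lambda_-}.$$

In curvature $-1$ we have $\Lambda_\pm=1$. So $T_\varepsilon\sim\log(1/\varepsilon)$ for every $c$, and (1) fails for $K<\beta$.

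**Theorem 3.** *For kinetic Brownian motion in negative curvature,*
$$\min(\beta_0,\gamma/2)\le\liminf_{\varepsilon\to0}\nu_\varepsilon\le\limsup_{\varepsilon\to0}\nu_\varepsilon\le\beta_0 .$$
*Thus Drouot's conjecture holds whenever $\beta_0\le\gamma/2$. This includes:*

*(a) every negatively curved locally symmetric $M$;*

*(b) for any negatively curved $M$ and primitive class in $H^1(M;\mathbb Z)$, the associated cyclic covers of sufficiently large degree.*

On a hyperbolic surface with first nonzero Laplace eigenvalue $\lambda_1$, the list of resonances in [DFG] now gives
$$\nu_\varepsilon\to\tfrac12-\sqrt{\max(0,\tfrac14-\lambda_1)}.$$
I do not settle Drouot's conjecture when $\beta_0>\gamma/2$.

### 1.3 Method

The strategy resembles Ren and Tao's treatment of large noise on locally symmetric spaces [RT1], which we follow in using a Schur complement. There, left translations commute with both the flow and the noise, and a Casimir operator splits the problem into sectors. An estimate uniform in the noise excludes the large sectors, and a Schur complement treats the rest.

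A general $N$ has no such symmetry, but it acquires one at high frequency near the trapped set. There it is modelled on the Heisenberg group, whose central Casimir element is $X$. In each sector the left translations split off a multiplicity space on which the noise acts trivially. On the other factor the noise is a random phase-space translation. We move its unstable part to time $0$ and its stable part to time $t$, where both are bounded in law independently of $t$.

For $\varepsilon=0$, the threshold $\gamma/2$ is due to Tsujii [T] (see also [NZ]). The wave packets, the type of weight and the tensor decomposition below are adapted from [CF, F, T, FT]. We prove the properties that we need.

**Conventions.** Fix $\Lambda\in(0,\Lambda_-)$, $\gamma'\in(\gamma/2,\gamma)$ and $\beta_1,\beta_2$ with
$$\beta<\beta_2<\beta_1<\min(K\Lambda,\gamma'/2).$$
Throughout, $\varepsilon\ge0$ is small and $\langle\cdot\rangle=(1+|\cdot|^2)^{1/2}$. Constants never depend on $\varepsilon$ or $t$ unless this is indicated.

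## 2. Finite-time estimates

### 2.1 Charts

Write $p=(y,z)\in\mathbb R^{2d}\times\mathbb R$ and $y=(y_+,y_-)$. Set
$$\sigma(y,y')=y_+\cdot y'_--y_-\cdot y'_+,\qquad \alpha_0=dz+\tfrac12\sigma(y,dy).$$
The form $\alpha_0$ is preserved by linear symplectic maps in $y$, and by the Heisenberg left translations $(y,z)\mapsto(a+y,c+z-\frac12\sigma(a,y))$.

The spaces $E_u,E_s$ are transverse Lagrangians in $\ker\alpha$. Composing a finite Darboux atlas with the maps above, we get charts $\kappa_x$ on a fixed ball, with uniform $C^\infty$ bounds. They satisfy $\kappa_x(0)=x$ and $\kappa_x^*\alpha=\alpha_0$, and they identify $E_u(x),E_s(x)$ with the $y_+$ and $y_-$ planes. We normalize the volume to be Lebesgue measure in these charts.

In charts, $\varphi_t$ commutes with $\partial_z$, so it has the form $(g(y),z+k(y))$. Invariance of $\alpha_0$ gives $dk=\frac12\sigma(y,dy)-\frac12\sigma(g,dg)$. Hence
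$$\kappa_{\varphi_tx}^{-1}\varphi_t\kappa_x(y,z)=\big(Ay+O_t(|y|^2),\ z+O_t(|y|^3)\big),\qquad A=\operatorname{diag}(A_+,A_+^{-T}).\tag{2}$$
Here $\|A_+^{-1}\|\le Ce^{-\Lambda t}$ and $C^{-1}e^{\gamma't}\le|\det A_+|\le Ce^{Ct}$.

### 2.2 The stochastic flow

Let $\Phi_t$ solve $d\Phi=X\,dt+\delta\sum V_j\circ dB^j$, where $\delta=\sqrt{2\varepsilon}$. It consists of volume-preserving diffeomorphisms, and $\mathbb E[u\circ\Phi_t]=U_\varepsilon(t)^*u$. Therefore
$$U_\varepsilon(t)u=\mathbb E[u\circ\Phi_t^{-1}].\tag{3}$$

The map $\Psi^\delta_t=\varphi_{-t}\circ\Phi_t$ solves $d\Psi=\delta\sum(\varphi_t^*V_j)\circ dB^j$. We apply the standard theory of stochastic flows [K, Ch. 4], with $\delta$ as an extra coordinate. It shows that $\Psi_t^\delta$ and its inverse are jointly smooth in $(\delta,x)\in[0,1]\times N$. Their $C^k$ norms have all moments, locally uniformly in $t$. Moreover $\Psi_t^0=\mathrm{id}$, and
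$$Z:=\partial_\delta\Psi_t^\delta|_{\delta=0}=\sum_j\int_0^t\varphi_s^*V_j\,dB^j_s\tag{4}$$
is a section of $\ker\alpha$. By (3), $U_\varepsilon(t)$ is bounded on each Sobolev space, uniformly in $\varepsilon$ and locally uniformly in $t$.

### 2.3 Smoothing

**Lemma 4.** *For smooth sections $Y_1,\dots,Y_k$ of $\ker\alpha$ and $\varepsilon>0$,*
$$\|\varepsilon^{k/2}Y_1\cdots Y_kU_\varepsilon(1)\|_{L^2\to L^2}\le C,\qquad\|U_\varepsilon(1)\|_{L^2\to L^\infty}\le C\varepsilon^{-(d+1)/2}.$$
*The same bounds hold for $U_\varepsilon(1)^*$.*

*Proof.* The function $v(s)=(U_\varepsilon(s)u)\circ\varphi_s$ solves $\partial_sv=\varepsilon\sum(\varphi_s^*V_j)^2v$. In the chart $\kappa_x$, write
$$\varphi_s^*V_j=\sum_i a_{ji}(s,y,z)H_i,\qquad H_i=\partial_{y_i}-\tfrac12\sigma(y,e_i)\partial_z .$$
On $(0,2)\times\{|p|<2\}$, the function $\tilde v=v(s,\kappa_x(\varepsilon^{1/2}y,\varepsilon z))$ solves
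$$\partial_s\tilde v=\sum\tilde V_j^2\tilde v,\qquad\tilde V_j=\sum_i a_{ji}(s,\varepsilon^{1/2}y,\varepsilon z)H_i .$$

The fields $\tilde V_j$ are bounded in $C^\infty$, uniformly in $x$ and $\varepsilon$. By (H), each $H_i$ is a combination of the $\tilde V_j$ and $[\partial_s,\tilde V_j]$, with uniformly smooth coefficients. Also $\partial_z=\pm[H_1,H_{d+1}]$. So Hörmander's condition holds uniformly.

The constants in his interior estimates depend only on these bounds [Hö, proof of Theorem 22.2.1]. Each derivative of $\tilde v$ at $(s,p)=(1,0)$ is therefore at most $C\|\tilde v\|_{L^2}$. Scaling back,
$$|\varepsilon^{k/2}Y_1\cdots Y_kv(1)|^2(x)\le C\varepsilon^{-d-1}\int_0^2\!\!\int_{\mathrm{Box}_x}|v|^2,$$
where $\mathrm{Box}_x$ is the image of $\{|p|<2\}$. Since $\|v(s)\|\le\|u\|$, the case $k=0$ gives the second bound.

In one of finitely many charts, $\mathrm{Box}_x$ lies in the left translate by $x$ of $\{|y|\le C\varepsilon^{1/2},|z|\le C\varepsilon\}$. So a given point lies in $\mathrm{Box}_x$ only for $x$ in a set of measure $O(\varepsilon^{d+1})$. Integration in $x$ gives the first bound, because $\varphi_1$ preserves $\ker\alpha$. For the adjoint, replace $X$ by $-X$. ∎

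## 3. Wave packets and a weighted space

### 3.1 Packets

Embed $N$ in a Euclidean space and identify $T^*N$ with $TN$. For $\rho=(x,\xi)$ put $r=r(\rho)=\langle\xi\rangle^{1/2}$. Give $T^*N$ the metric $r^2|dx|^2+r^{-2}|d\xi|^2$.

Outside a compact set, this metric is uniformly equivalent to the cone metric over $S^*N$ with radial variable $r$. Hence balls of radius $\ell\ge1$ have Liouville volume $\asymp\ell^{2D}$, the functions $r$ and $\xi/r$ are Lipschitz, and
$$\langle\operatorname{dist}(\rho,\rho')\rangle\asymp1+\min(r,r')|x-x'|+\frac{|\xi-\xi'|}{\max(r,r')}.\tag{5}$$
The cotangent lift $\tilde F$ of a diffeomorphism $F$ is bi-Lipschitz, with constants polynomial in the $C^2$ norms of $F^{\pm1}$. The lift of a vector field $Y$ has length at most $C\|Y\|_{C^1}r$.

A *packet at $\rho$* is a function $f_\rho(p)=e^{i\xi\cdot p}a_\rho(p)$ on $N$ such that
$$|\nabla^ka_\rho(p)|\le C_{k,l}\,r^{D/2+k}\langle r(p-x)\rangle^{-l}\quad\text{for all }k,l.$$
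Families of packets are assumed measurable in $\rho$, with uniform constants.

**Lemma 5.**

*(a) For two families, $|\langle f_\rho,f'_{\rho'}\rangle|\le C_l\langle\operatorname{dist}(\rho,\rho')\rangle^{-l}$ for all $l$.*

*(b) The function $f_\rho\circ F^{-1}$ is a packet at $\tilde F\rho$, with constants polynomial in the $C^k$ norms of $F^{\pm1}$.*

*(c) For a vector field $Y$, we have $Yf_\rho=i\xi(Y(x))f_\rho+rf'_\rho$ for another family $f'$.*

*Proof.* (a) Suppose $r\ge r'$. Let $\Theta(p)$ be the gradient on $N$ of $(\xi-\xi')\cdot p$. Its derivatives are $O(r^2)$. So repeated integration by parts with
$$(1-ir^{-2}\Theta\cdot\nabla)/(1+r^{-2}|\Theta|^2)$$
bounds the inner product by
$$C_l\,r^D\int\langle r(p-x)\rangle^{-l}\langle r'(p-x')\rangle^{-l}\langle\Theta(p)/r\rangle^{-l}dp .$$
Since $\xi,\xi'$ are tangent at $x,x'$, we have $|\xi-\xi'|\le|\Theta(p)|+Cr^2|p-x|+Cr'^2|p-x'|$. Now use (5).

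(b) Let $\tilde F\rho=(x',\xi')$. The function $\xi\cdot F^{-1}(p)-\xi'\cdot p$ is critical at $x'$ and has derivatives $O(r^2)$. The $k$-th derivatives of the corresponding phase factor are therefore $O(r^k\langle r(p-x')\rangle^k)$, and this factor can be absorbed into the amplitude.

(c) Use $\xi\cdot(Y(p)-Y(x))=O(r^2|p-x|)$. ∎

Put $T_fu(\rho)=\langle u,f_\rho\rangle$. We need one such transform that is an isometry.

Choose $\chi_i$ with $\sum\chi_i^2=1$, each supported in the interior of a closed cube in a Darboux chart. Regard each cube as a torus. Take a real $\psi\in C_c^\infty(\{|\theta|<1/2\})$ with $\|\psi\|_{L^2}=1$, and set
$$\psi_\xi(\theta)=\langle\theta\rangle^{-D/4}\psi\big((\theta-\xi)/\langle\theta\rangle^{1/2}\big),\qquad T_iu(x,\xi)=\big(\psi_\xi(-i\partial)\chi_iu\big)(x).$$
This defines $T_iu$ over the cube, and we extend it by zero.

We have $\int\psi_\xi(\theta)^2d\xi=1$, and $\langle\theta\rangle\asymp\langle\xi\rangle$ on the support of $\psi_\xi$. By Plancherel, $T=(T_i)_i$ satisfies
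$$T^*T=1,\qquad\|r^{2k}Tu\|_{L^2}\asymp\|u\|_{H^k}\quad(k\in\mathbb R).$$

The functions $\theta\mapsto r^{D/2}\psi_\xi(\xi+r\theta)$ are bounded in $C_c^\infty$. By Poisson summation, $T_iu(\rho)=\langle u,e^i_\rho\rangle$ for a family of packets $e^i_\rho$. Indeed, the nonzero lattice terms are $O(r^{-\infty})$ on $\operatorname{supp}\chi_i$, and the chart phase is converted to the ambient one as in (b). From now on we omit the finite index $i$.

For any other family, $T_f=(T_fT^*)T$. So Lemma 5(a) and Schur's test give
$$\|r^{2k}T_fu\|\le C\|u\|_{H^k}.\tag{6}$$

### 3.2 The weight

Write $\xi=\omega\alpha+\eta$ with $\eta(X)=0$. Split $\eta=\eta_++\eta_-$, where $\eta_+$ vanishes on $E_u\oplus\mathbb RX$ and $\eta_-$ on $E_s\oplus\mathbb RX$. The flow $\tilde\varphi_t$ preserves $\omega$.

Choose continuous adapted norms, for which $e^{-\Lambda t}|\eta_+|$ is nondecreasing and $e^{\Lambda t}|\eta_-|$ is nonincreasing along orbits. Put $|\eta|=\max|\eta_\pm|$. Let $2a\in(0,1)$ be a Hölder exponent of the Anosov splitting. For a covector $\zeta$ at $x$ annihilating $X$, define
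$$b(\zeta)=\max(1,|\zeta|),\qquad F_\pm=\max(1,|\zeta_\pm|\,b^{a-1}),\qquad w_x(\zeta)=(F_-/F_+)^{2K/a}.$$
Finally set
$$\zeta(\rho)=\frac{\eta}{\max(1,|\omega|,|\eta|)^{1/2}},\qquad b(\rho)=b(\zeta(\rho)),\qquad W(\rho)=w_x(\zeta(\rho)).$$
Then $W\circ\tilde\varphi_t\le C_tW$, and
$$W^{\pm1}\le b^{2K}\le C\langle\eta\rangle^K.\tag{7}$$

**Lemma 6.** *There are $m,c>0$ with the following properties.*

*(a) $W(\rho')\le CW(\rho)\langle\operatorname{dist}(\rho,\rho')\rangle^m$ and $w_x(\zeta')\le Cw_x(\zeta)\langle\zeta-\zeta'\rangle^m$.*

*(b) If $\langle\operatorname{dist}(\rho,\rho')\rangle\le c\,b(\rho)^a$, then $W(\rho')\asymp W(\rho)$.*

*(c) If $b(\tilde\varphi_s\rho)>1$ for $0\le s\le t$, then $W(\tilde\varphi_t\rho)\le e^{-K\Lambda t}W(\rho)$.*

*(d) For $t\ge0$,*
$$\frac{w_{\varphi_tx}(\tilde\varphi_t\zeta)}{w_x(\zeta)}\le\max\big(e^{-2K\Lambda t},\ b(\zeta)^{-2K}b(\tilde\varphi_t\zeta)^{-2K}\big).$$

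*Proof.* For (a) and (b) we may use Riemannian norms and $\zeta=\eta/r$, since this changes $W$ by a bounded factor. Then $W\asymp(n_-/n_+)^{2K/a}$, where $n_\pm=\langle\zeta\rangle^{1-a}+|\zeta_\pm|$.

The map $\rho\mapsto\zeta$ is Lipschitz, $|\zeta|\le Cr$, and $r|x-x'|\le C\langle\operatorname{dist}\rangle$. Hence
$$|n_\pm(\rho')-n_\pm(\rho)|\le C\operatorname{dist}+C|\zeta||x-x'|^{2a}\le C\langle\operatorname{dist}\rangle\langle\zeta\rangle^{-a}n_\pm(\rho).$$
This gives (b). Together with the same inequality for $\rho,\rho'$ exchanged, it gives (a). The argument for $w_x$ is the same, without the Hölder term.

For (c), put $q=\frac12\log\max(1,|\omega|,|\eta|)$. While $b>1$,
$$\log F_\pm=\max\big(0,\ \log|\eta_\pm|-(1-a)\log|\eta|-aq\big).$$
Where $|\eta|=|\eta_+|$, the function $q$ is nondecreasing and grows at most half as fast as $\log|\eta|$. So $\log F_+=a(\log|\eta|-q)$ grows at rate at least $a\Lambda/2$, and $F_-$ is nonincreasing. Where $|\eta|=|\eta_-|$, the same reasoning shows that $\log F_-$ decreases at rate at least $a\Lambda/2$ and $F_+$ is nondecreasing. This proves (c).

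With $q=0$, this computation proves (d) when $|\tilde\varphi_s\zeta|>1$ on $[0,t]$. Otherwise $|\zeta_+|\le1$ and $|\tilde\varphi_t\zeta_-|\le1$. Then $w=b^{2K}$ at time $0$ and $w=b^{-2K}$ at time $t$. ∎

Let $\mathcal H=\{u\in\mathcal D':WTu\in L^2\}$, with norm $\|WTu\|$. By (7), $H^K\subset\mathcal H\subset H^{-K}$. By Lemmas 5(a) and 6(a) and Schur's test, $T^*W^{-1}:L^2\to\mathcal H$ is bounded. It is a left inverse of $WT$. Truncating $Tu$ shows that $C^\infty$ is dense in $\mathcal H$.

We study
$$\mathcal A_\varepsilon(t)=WT\,U_\varepsilon(t)\,T^*W^{-1}.$$
On $L^2=\operatorname{ran}(WT)\oplus\ker(T^*W^{-1})$, this operator is $U_\varepsilon(t)|_{\mathcal H}\oplus0$.

**Lemma 7.** *For $\varepsilon>0$,*
$$\|U_\varepsilon(1)\|_{L^2\to\mathcal H}+\|U_\varepsilon(1)\|_{\mathcal H\to L^2}\le C\varepsilon^{-K/2}.\tag{8}$$
*If $\tau\ge1$, $t\ge2$ and $\Omega=\{\varepsilon r^2\ge\tau\}$, then for every $k$,*
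$$\|1_\Omega\mathcal A_\varepsilon(t)1_\Omega\|\le C_k\tau^{-k}.\tag{9}$$

*Proof.* We claim that, for every family $f$, the norm
$$\|(\varepsilon^{1/2}|\eta|)^j(1+\varepsilon r^2)^kT_fu\|$$
is bounded by finitely many norms $\|\varepsilon^{l/2}Y_1\cdots Y_lu\|$, with the $Y_i$ sections of $\ker\alpha$.

For $j=0$ this follows from (6), since such fields and their brackets span $TN$. For the inductive step, $|\eta|\le C\sum|\xi(Y)|$ over finitely many such $Y$. Lemma 5(c) gives
$$|\xi(Y)T_fu|\le|T_f(Y^*u)|+r|T_{f'}u|,$$
and the claim follows.

Put $q_\varepsilon=1+\varepsilon^{1/2}(|\eta|+r)$. By the claim and Lemma 4, the operators $q_\varepsilon^kTU_\varepsilon(1)$ and $q_\varepsilon^kTU_\varepsilon(1)^*$ are uniformly bounded on $L^2$. By (7), $W^{\pm1}\le C\varepsilon^{-K/2}q_\varepsilon^K$. This proves (8).

On $\Omega$ we have $b\le Cq_\varepsilon$ and $q_\varepsilon\ge\tau^{1/2}$. Writing $U_\varepsilon(t)=U_\varepsilon(1)U_\varepsilon(t-2)U_\varepsilon(1)$ gives (9). ∎

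## 4. The Heisenberg sector

On $L^2(\mathbb R^D)$, with $z$ as a passive variable, define
$$R_vf(y)=e^{\frac i2\sigma(y,v)}f(y-v),\qquad L_uf(y)=e^{-\frac i2\sigma(y,u)}f(y-u),\qquad A_*f(y)=f(A^{-1}y).$$
The operators $R_v$ and $L_u$ are the right and left Heisenberg translations for a fixed central character. They commute, and $A_*R_v=R_{Av}A_*$.

For $p_0=(y_0,z_0)$, let $G_{p_0,\theta}(p)=e^{i\theta\cdot p-|p-p_0|^2/4}$. Define
$$\|f\|_x^2=\int w_x\big(\theta_y-\tfrac12\sigma(y_0,\cdot)\big)^2\,|\langle f,G_{p_0,\theta}\rangle|^2\,dp_0\,d\theta .\tag{10}$$

**Proposition 8.** *Let $t,\tau\ge0$, let $A$ be as in (2), and let $v=\sqrt{2\tau}\,Z(x)\in\mathbb R^{2d}$ with $Z$ as in (4). The operator norm from $\|\cdot\|_x$ to $\|\cdot\|_{\varphi_tx}$ satisfies*
$$\mathbb E\|A_*R_v\|\le C(1+\tau)^me^{-\beta_1t}.$$

*Proof.* **Step 1: splitting off the multiplicity.** Consider the unitary map
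$$\mathcal WF(y)=(2\pi)^{-d/2}\int e^{iy_+\cdot s}F(s+y_-/2,\,s-y_-/2)\,ds .$$
It identifies $L^2(\mathbb R^D)$ with $L^2(\mathbb R^d_q)\otimes\mathcal M$, where $\mathcal M=L^2(\mathbb R^d_{q'}\times\mathbb R_z)$. Substitution gives the following, up to constant phases:

- $R_v=\pi(v)\otimes1$, where $\pi(v)g(q)=e^{-iv_+\cdot q}g(q-v_-)$;
- $L_u$ acts only on $q'$, by modulation and translation;
- $A_*=\mathcal D\otimes(\text{a unitary})$, where $\mathcal Dg(q)=|\det A_+|^{1/2}g(A_+^Tq)$.

Let $g_0=\pi^{-d/4}e^{-|q|^2/2}$ and $g_v=\pi(v)g_0$. Then $\mathcal W(g_0\otimes g_0)$ is a multiple of $e^{-|y|^2/4}$. Applying $R_vL_u$ produces the Gaussian with $y_0=u+v$ and $\theta_y=\frac12\sigma(u-v,\cdot)$. For this Gaussian the argument of $w_x$ in (10) is $-\sigma(v,\cdot)$, which does not involve $u$.

Write $w_x(v)$ for this value of the weight. The identification $v\mapsto-\sigma(v,\cdot)$ sends $v_\pm$ to $\zeta_\pm$ and $A$ to $\tilde\varphi_t$. Integrating out $u,z_0,\theta_z$ gives
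$$\|f\|_x^2=\mathrm{const}\int w_x(v)^2\,\|\langle f,g_v\rangle_{L^2_q}\|_{\mathcal M}^2\,dv .$$
By Lemma 6(a), $R_v$ has norm at most $C\langle v\rangle^m$ for $\|\cdot\|_x$.

**Step 2: the bound $\|A_*\|\le Ce^{-\beta_1t}$.** Replace $w_x$ and $w_{\varphi_tx}$ by equivalent weights $w,w'$ with values in $2^{\mathbb Z}$. It suffices to bound the operator on $L^2(\mathbb R^{2d})$ with kernel $\varrho\,\mathsf k$, where
$$\mathsf k(v',v)=(2\pi)^{-d}\langle\mathcal Dg_v,g_{v'}\rangle,\qquad\varrho(v',v)=w'(v')/w(v).$$

The kernel $\mathsf k$ defines a contraction. So does $\mathsf k1_{\varrho=2^l}$, because it is the orthogonal sum over $j$ of the blocks $1_{w'=2^{j+l}}\,\mathsf k\,1_{w=2^j}$. Summing over $l$, the part of $\varrho\,\mathsf k$ where $\varrho\le e^{-\beta_1t}$ has norm at most $2e^{-\beta_1t}$.

For the remaining part, put
$$\mathsf e=(\mathsf e_+,\mathsf e_-)=(A_+^{-1}v'_+-v_+,\ v'_--A_+^{-T}v_-).$$
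A change of variables, integration by parts, and the bound $\|A_+^{-1}\|\le C$ give
$$|\mathsf k|=\frac{(2\pi)^{-d}}{|\det A_+|^{1/2}}\Big|\int g_0(q)e^{i\mathsf e_+\cdot q}g_0(A_+^{-T}q-\mathsf e_-)\,dq\Big|\le C_l\,e^{-\gamma't/2}\langle\mathsf e\rangle^{-l}.$$
The point $v^*=(A_+^{-1}v'_+,v_-)$ satisfies $|v-v^*|\le|\mathsf e|$ and $|v'-Av^*|\le|\mathsf e|$. By Lemma 6(a) and (d),
$$\varrho\le C\langle\mathsf e\rangle^{2m}\max\big(e^{-2K\Lambda t},\ \langle v_-\rangle^{-2K}\langle v'_+\rangle^{-2K}\big).$$
Split the set $\{\varrho>e^{-\beta_1t}\}$ according to which term attains this maximum.

Where the first term does, $\langle\mathsf e\rangle^{2m}\ge ce^{(2K\Lambda-\beta_1)t}$. So $\varrho|\mathsf k|\le C_le^{-lt}\langle\mathsf e\rangle^{-l}$ for every $l$. For large $l$, the integrals of $\langle\mathsf e\rangle^{-l}$ in $v$ and in $v'$ are $O(|\det A_+|)=O(e^{Ct})$. Schur's test bounds this part by $Ce^{-\beta_1t}$.

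Where the second term does, let $n=\gamma'/(2\beta_1)>1$ and use $\varrho\le e^{(n-1)\beta_1t}\varrho^n$. We have $2Kn>\gamma'/\Lambda>d/2$. The change of variables $(v,v')\mapsto(\mathsf e,v'_+,v_-)$ preserves measure. So the Hilbert–Schmidt norm of this part is at most
$$Ce^{(n-1)\beta_1t-\gamma't/2}=Ce^{-\beta_1t}.$$

**Step 3: the noise.** Up to a phase,
$$A_*R_v=R_{Av_-}A_*R_{v_+}.$$
By (4), with superscripts denoting unstable and stable components,
$$v_+=\sqrt{2\tau}\sum_j\int_0^td\varphi_{-s}V_j^{\rm u}(\varphi_sx)\,dB^j_s,\qquad Av_-=\sqrt{2\tau}\sum_j\int_0^td\varphi_{t-s}V_j^{\rm s}(\varphi_sx)\,dB^j_s .$$
The integrands are deterministic, of sizes $O(e^{-\Lambda s})$ and $O(e^{-\Lambda(t-s)})$. Both vectors are therefore centred Gaussians of variance at most $C\tau$, uniformly in $t$. By Steps 1 and 2,
$$\mathbb E\|A_*R_v\|\le Ce^{-\beta_1t}\,\mathbb E\big[\langle v_+\rangle^m\langle Av_-\rangle^m\big]\le C(1+\tau)^me^{-\beta_1t}.\qquad∎$$

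## 5. Uniform contraction at high frequency

**Proposition 9.** *There are $t_0\ge2$ and $r_0$ such that, for all small $\varepsilon\ge0$,*
$$\|\mathcal A_\varepsilon(t_0)1_{r>r_0}\|\le e^{-\beta_2t_0}.$$

*Proof.* Fix $\vartheta>0$ with $m\vartheta<\beta_1-\beta_2$. For $t\ge2$ put $\tau=e^{\vartheta t}$ and $\mathcal A=\mathcal A_\varepsilon(t)$. We choose parameters $\ell,b_0,r_0$ in this order, depending on $t$. Constants $C$ are independent of all four.

**Step 1: a kernel bound.** By (3), the kernel of $\mathcal A$ is
$$k_\varepsilon(\rho',\rho)=\frac{W(\rho')}{W(\rho)}\,\mathbb E\langle e_\rho\circ\Phi_t^{-1},e_{\rho'}\rangle .$$
Let $\mathcal N$ denote random variables whose moments are bounded in terms of $t$. Integration in $\delta$ gives $\operatorname{dist}(\tilde\Phi_t\rho,\tilde\varphi_t\rho)\le\mathcal N\varepsilon^{1/2}r$. Also $r\le\mathcal Nr'\langle\operatorname{dist}(\rho',\tilde\Phi_t\rho)\rangle$. Hence
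$$\langle\operatorname{dist}(\rho',\tilde\varphi_t\rho)\rangle\le\mathcal N\big(1+\varepsilon^{1/2}\min(r,r')\big)\langle\operatorname{dist}(\rho',\tilde\Phi_t\rho)\rangle .$$
Lemmas 5(a), 5(b) and 6(a) now give, for every $l$,
$$|k_\varepsilon(\rho',\rho)|\le C_{t,l}\big(1+\varepsilon^{1/2}\min(r,r')\big)^{l+m}\langle\operatorname{dist}(\tilde\varphi_{-t}\rho',\rho)\rangle^{-l}.\tag{11}$$

Put $\mathcal A'=\mathcal A-1_\Omega\mathcal A1_\Omega$, with $\Omega$ as in Lemma 7. (It is empty when $\varepsilon=0$.) By (9),
$$\|\mathcal A-\mathcal A'\|\le Ce^{-\beta_1t}.\tag{12}$$
The kernel of $\mathcal A'$ is supported where $\varepsilon\min(r,r')^2\le\tau$. It is therefore bounded by $C_{t,l}\langle\operatorname{dist}(\tilde\varphi_{-t}\rho',\rho)\rangle^{-l}$. In particular, $\|\mathcal A\|\le C_t$.

**Step 2: localization.** Take a maximal $\ell$-separated set $\{\rho_j\}$, and partition $T^*N$ into measurable cells $\mathcal C_j\subset B(\rho_j,\ell)$. Put $\mathcal C'_j=\tilde\varphi_tB(\rho_j,2\ell)$. By the volume estimate for balls, the sets $\mathcal C'_j$ overlap at most $C$ times.

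By Schur's test, $\|\mathcal A'-\sum1_{\mathcal C'_j}\mathcal A'1_{\mathcal C_j}\|\le C_t/\ell$. Choose $\ell$ so that this is at most $e^{-\beta_1t}$. Then
$$\|\mathcal A1_{r>r_0}\|\le Ce^{-\beta_1t}+C\sup_{r(\rho_j)\ge r_0-C\ell}\|1_{\mathcal C'_j}\mathcal A'1_{\mathcal C_j}\| .\tag{13}$$
Fix such a $j$ and write $\mathcal C,\mathcal C'$ for the two sets. By (12), we may estimate the corresponding block of either $\mathcal A$ or $\mathcal A'$.

**Step 3: cells with $b(\rho_j)\ge b_0$.** Along the orbit segment $b\ge b_0/C_t$, and $\mathcal C'\subset B(\tilde\varphi_t\rho_j,C_t\ell)$. For $b_0$ large, Lemma 6(b) and (c) give
$$\sup_{\mathcal C'}W\le Ce^{-K\Lambda t}\inf_{\mathcal C}W .$$
Since $TU_\varepsilon(t)T^*$ is a contraction, $\|1_{\mathcal C'}\mathcal A1_{\mathcal C}\|\le Ce^{-\beta_1t}$.

**Step 4: cells with $b(\rho_j)<b_0$.** Put $h=|\omega(\rho_j)|^{-1}$. Then $h\to0$ uniformly as $r_0\to\infty$. For $r_0$ large we have $C^{-1}\le hr^2\le C$ on $\mathcal C\cup\mathcal C'$.

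If $\varepsilon\ge C\tau h$, both sets lie in $\Omega$ and the block of $\mathcal A'$ vanishes. So assume $\varepsilon=\tau'h$ with $0\le\tau'\le C\tau$. We may also assume $\omega(\rho_j)>0$. Indeed, $W$ is even, and complex conjugation commutes with $U_\varepsilon$ and turns packets at $(x,\xi)$ into packets at $(x,-\xi)$.

Let $x$ be the base point of $\rho_j$ and $x'=\varphi_tx$. With a fixed cutoff $\chi$ equal to $1$ near $0$, define
$$S_xu(p)=h^{D/4}e^{-iz/\sqrt h}\chi(\sqrt hp)\,u(\kappa_x(\sqrt hp)).$$
In the chart $\kappa_x$, write $\rho\in\mathcal C$ as $(\sqrt h\,p_\rho,\ h^{-1}dz+h^{-1/2}\theta_\rho)$. The map $\rho\mapsto(p_\rho,\theta_\rho)$ preserves measure, and its range is bounded in terms of $t$.

For small $h$, the packet bounds give
$$S_xe_\rho(p)=e^{i\theta_\rho\cdot p}a_\rho(p-p_\rho),$$
with $a_\rho$ in a bounded set of Schwartz functions *independent of $t$*. Since $\eta=\xi-\omega\alpha_0$,
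$$\zeta(\rho)=\theta_{\rho,y}-\tfrac12\sigma(y_\rho,\cdot)+o(1)\qquad(h\to0).$$
By continuity of $w$, for small $h$ the value $W(\rho)$ is within a factor $2$ of the weight in (10) at $(p_\rho,\theta_\rho)$. The same statements hold for $\mathcal C'$ in the chart $\kappa_{x'}$.

The products $\langle S_xe_\rho,G_{p_0,\theta}\rangle$ decay rapidly in $(p_0-p_\rho,\theta-\theta_\rho)$. By Lemma 6(a) and Schur's test, the operators
$$\mathcal IF=\int_{\mathcal C}F(\rho)W(\rho)^{-1}S_xe_\rho\,d\rho,\qquad\mathcal Jf(\rho')=W(\rho')\langle f,S_{x'}e_{\rho'}\rangle$$
therefore satisfy
$$\|\mathcal IF\|_x\le C\|F\|_{L^2(\mathcal C)},\qquad\|\mathcal Jf\|_{L^2(\mathcal C')}\le C\|f\|_{x'}.\tag{14}$$

We next compare $\Phi_t$ with the model. Since $Z$ is tangent to $\ker\alpha_0$, it has the form $(Z_y,-\frac12\sigma(y,Z_y))$ in the chart. Expand $\Psi_t^\delta$ to second order in $(\delta,\sqrt hp)$, where $\delta=\sqrt{2\tau'h}$, and then apply (2). With $v=\sqrt{2\tau'}Z(x)$, this gives
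$$h^{-1/2}\kappa_{x'}^{-1}\Phi_t\kappa_x(\sqrt hp)=\Big(A(y+v)+O(\sqrt h),\ z+\sqrt h\big(\phi-\tfrac12\sigma(y,v)\big)+O(h)\Big).\tag{15}$$
The real random number $\phi$ comes from the $\delta^2$ term and does not depend on $p$. For fixed $t$ and almost every sample, the errors are uniform in $x$, in $\tau'\le C\tau$, and for $p$ in bounded sets.

Insert (15) into $\langle e_\rho\circ\Phi_t^{-1},e_{\rho'}\rangle=\int e_\rho\,\overline{e_{\rho'}\circ\Phi_t}$. With $f=S_xe_\rho$ and $f'=S_{x'}e_{\rho'}$, we obtain
$$\begin{aligned}\langle e_\rho\circ\Phi_t^{-1},e_{\rho'}\rangle&=e^{-i\phi}\int e^{\frac i2\sigma(y,v)}f(y,z)\,\overline{f'(A(y+v),z)}\,dp+o(1)\\&=e^{-i\phi}\langle A_*R_vf,f'\rangle+o(1).\end{aligned}$$
Here (15) is used on a large ball in $p$. Outside that ball both integrals are uniformly small, by Cauchy–Schwarz and the decay of $e_\rho$.

The error tends to $0$ almost surely, uniformly in $j,\tau',\rho,\rho'$. It is bounded by a deterministic constant, so it also tends to $0$ in expectation. The volumes of $\mathcal C,\mathcal C'$ and the values of $W^{\pm1}$ on them are bounded in terms of $t$. Hence
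$$1_{\mathcal C'}\mathcal A1_{\mathcal C}=\mathbb E\big[e^{-i\phi}\mathcal JA_*R_v\mathcal I\big]+o(1),$$
with the error measured in Hilbert–Schmidt norm. By (14) and Proposition 8, for $r_0$ large this block has norm at most $C\tau^me^{-\beta_1t}$.

**Conclusion.** By (13), $\|\mathcal A1_{r>r_0}\|\le Ce^{-(\beta_1-m\vartheta)t}$, with $C$ independent of $t$. Take $t=t_0$ large. ∎

## 6. Proof of Theorem 1

**The Schur complement.** Write $\mathcal A_\varepsilon=\mathcal A_\varepsilon(t_0)$ in blocks $\mathcal A_{ij}$, $i,j\in\{0,1\}$, for the splitting $L^2(r\le r_0)\oplus L^2(r>r_0)$.

As $\varepsilon\to0$, we have $k_\varepsilon\to k_0$ pointwise. By (11), the convergence holds in $L^2$ on each set $\{\min(r,r')\le r_1\}$. So $\mathcal A_{00},\mathcal A_{01},\mathcal A_{10}$ are compact and converge in norm. The block $\mathcal A_{11}$ has norm at most $e^{-\beta_2t_0}$, and both it and its adjoint converge strongly.

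For $|\mu|\ge e^{-\beta t_0}$, put
$$\mathcal G=(\mu-\mathcal A_{11})^{-1},\qquad E=\mu-\mathcal A_{00}-\mathcal A_{01}\mathcal G\mathcal A_{10}.$$
Then $\mu-\mathcal A_\varepsilon$ is invertible exactly when $E$ is, and in that case
$$(\mu-\mathcal A_\varepsilon)^{-1}=\mathcal G+(1+\mathcal G\mathcal A_{10})E^{-1}(1+\mathcal A_{01}\mathcal G).\tag{16}$$
By compactness of the off-diagonal blocks, $\mathcal G\mathcal A_{10}$, $\mathcal A_{01}\mathcal G$ and $E$ converge in norm, locally uniformly in $\mu$.

**The limit $\varepsilon=0$.** For $\varepsilon=0$, the bound (11) holds locally uniformly in $t\ge0$. Since $C^\infty$ is dense, $U_0(t)$ is a strongly continuous semigroup on $\mathcal H$. The essential spectral radius of $U_0(t_0)$ is at most $e^{-\beta_2t_0}$, so $e^{\beta t}U_0(t)$ is quasi-compact.

By [EN, Theorem V.3.1], the spectrum of $X$ on $\mathcal H$ in $\{\operatorname{Re}\lambda\le\beta\}$ consists of finitely many eigenvalues of finite multiplicity. On the complementary invariant subspace, the semigroup decays at a rate strictly greater than $\beta$.

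The resolvent on $\mathcal H$ continues $(X-\lambda)^{-1}$, and $C^\infty$ is dense in $\mathcal H\subset\mathcal D'$. So these eigenvalues are exactly the resonances in the half-plane, with multiplicities. By hypothesis, the circle $\Gamma=\{|\mu|=e^{-\beta t_0}\}$ avoids the spectrum of $\mathcal A_0$.

**Small $\varepsilon$.** By (16), the resolvents of $U_\varepsilon(t_0)$ on $\mathcal H$ are uniformly bounded on $\Gamma$. Let $Q_\varepsilon$ be the spectral projector for the exterior of $\Gamma$. Integrating $\mu^n$ times the resolvent over $\Gamma$ gives
$$\|U_\varepsilon(nt_0)(1-Q_\varepsilon)\|_{\mathcal H\to\mathcal H}\le Ce^{-\beta nt_0},\qquad n\ge0.\tag{17}$$
Next integrate (16) over the boundary of a large annulus with inner circle $\Gamma$. The holomorphic term $\mathcal G$ contributes nothing. Hence $Q_\varepsilon\to Q_0$ in norm, and the ranks agree for small $\varepsilon$.

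For $\varepsilon>0$, the operator $U_\varepsilon(1)$ maps $\mathcal H$ to $L^2$ and $L^2$ to $C^\infty$. So $U_\varepsilon(t_0)$ is compact on both $\mathcal H$ and $L^2$. Its generalized eigenspaces for nonzero eigenvalues are the same in both spaces, and consist of smooth functions.

For smooth $u$, (17) and (8) place $(1-Q_\varepsilon)u$ in the $L^2$ spectral subspace for the interior of $\Gamma$. Thus $Q_\varepsilon$ agrees on $C^\infty$ with the $L^2$ spectral projector of $P_\varepsilon$ for $\{\operatorname{Re}\lambda\le\beta\}$.

Choose smooth $f_i$ such that the $Q_0f_i$ form a basis of $\operatorname{ran}Q_0$. The $Q_\varepsilon f_i$ then form a basis of $\operatorname{ran}Q_\varepsilon$, and in $\mathcal H$
$$P_\varepsilon Q_\varepsilon f_i=Q_\varepsilon P_\varepsilon f_i\to Q_0Xf_i=XQ_0f_i .$$
So the matrices of $P_\varepsilon$ in these bases converge, and hence so do the eigenvalues.

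For the first estimate of the theorem, write $t=nt_0+t'$ with $0\le t'<t_0$. Use (17), the inclusions $H^K\subset\mathcal H\subset H^{-K}$, and the uniform boundedness of $U_\varepsilon(t')$ on $H^K$.

For the second estimate, write $t=2+nt_0+t'$ and
$$U_\varepsilon(t)(1-Q_\varepsilon)=U_\varepsilon(1)\cdot U_\varepsilon(nt_0)(1-Q_\varepsilon)\cdot U_\varepsilon(1)\cdot U_\varepsilon(t').$$
Now apply (8) and (17). ∎

## 7. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Contact Anosov flows mix exponentially [L]. So $\beta_0>0$, and $0$ is a simple resonance with projector $\Pi$. For $\beta<\min(\beta_0,\gamma/2)$, the projector $Q_\varepsilon$ therefore has rank one. It equals $\Pi$, because $P_\varepsilon1=P_\varepsilon^*1=0$.

This proves (1) for $t\ge2$, and for $t\le2$ it follows from contractivity. The $L^1\to L^\infty$ bound follows from Lemma 4 and
$$U_\varepsilon(t)-\Pi=U_\varepsilon(1)(U_\varepsilon(t-2)-\Pi)U_\varepsilon(1).$$
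Letting $K\downarrow\beta/\Lambda_-$ in (1) gives the upper bound on $T_\varepsilon$.

For the lower bound, fix a smooth real $f$ of mean zero and norm one. Put $g(s)=U_0(s-t/2)f$ and $u(s)=U_\varepsilon(s)g(0)$. Then
$$\frac d{ds}\langle u,g\rangle=-\varepsilon\sum_j\langle V_ju,V_jg\rangle,\qquad\varepsilon\sum_j\int_0^t\|V_ju\|^2ds\le\frac12 .$$
For any $\Lambda'>\Lambda_+$ we have $\|V_jg(s)\|\le Ce^{\Lambda'|s-t/2|}$. By Cauchy–Schwarz,
$$\|U_\varepsilon(t)-\Pi\|\ge\langle u(t),g(t)\rangle\ge1-C\varepsilon^{1/2}e^{\Lambda't/2}.$$
Hence $T_\varepsilon\ge\log(1/\varepsilon)/\Lambda'-C$. ∎

**Proof of Theorem 3.** The lower bound follows from (1). The upper bound follows from Drouot's theorem [D] that every resonance is a limit of eigenvalues of $P_\varepsilon$. It remains to check $\beta_0\le\gamma/2$ in the two cases.

(a) One Casimir sector suffices. Let $f$ be a Laplace eigenfunction on $M$ with eigenvalue $\gamma^2/4+s^2$, $s>0$, lifted to $SM$ and normalized. By the mean value property, $\langle U_0(t)f,f\rangle$ is the spherical function with parameter $s$. Its Harish-Chandra expansion [He, Ch. IV] is
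$$e^{-\gamma t/2}\big(\mathbf c(s)e^{ist}+\mathbf c(-s)e^{-ist}+O(e^{-c't})\big),$$
with $\mathbf c(\pm s)\ne0$ and $c'>0$. Its Laplace transform $\langle(X-\lambda)^{-1}f,f\rangle$ therefore has poles at $\gamma/2\pm is$. So $\beta_0\le\gamma/2$.

(b) Let $\varpi$ be a closed one-form representing the class, and let $M_k$ be the associated connected $k$-fold cover. It has the same $\gamma$ as $M$. On functions that transform by the deck character $e^{2\pi i/k}$, the geodesic field of $M_k$ is conjugate to $X+(2\pi i/k)\varpi(v)$ on $SM$.

Multiplication by a smooth function preserves packets, so it is bounded on $\mathcal H$. The simple eigenvalue $0$ of $X$ therefore perturbs to an eigenvalue $\lambda_k\to0$ of this operator, and $\lambda_k$ is a resonance of $M_k$. It is nonzero, because the polar part at $0$ on $SM_k$ involves only the constants, which have trivial deck character. Thus $\beta_0(M_k)<\gamma/2$ for large $k$. ∎
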